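\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{ltheorem}{Theorem}
\renewcommand{\theltheorem}{\Alph{ltheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\def\R{\mathbb{R}}
\def\PP{\mathbb{P}}
\def\EE{\mathbb{E}}
\def\cC{\mathcal{C}}
\def\cU{\mathcal{U}}
\def\cO{\mathcal{O}}
\def\cH{\mathcal{H}}
\def\fX{\mathfrak{X}}
\def\fs{\mathfrak{s}}
\def\fu{\mathfrak{u}}
\def\hm{\hat m}
\def\tM{\tilde M}
\def\tg{\tilde g}
\def\tv{\tilde v}
\def\eps{\varepsilon}
\newcommand{\norm}[1]{\lVert #1\rVert}

\title[$C^r$-generic center exponents]{On the $C^r$-genericity of positive center exponents of conservative skew products and partially hyperbolic diffeomorphisms}
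\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study volume preserving partially hyperbolic skew products whose fibers have dimension at least two. For every $r\in(1,\infty]$ we prove that the integrated center exponent is positive on a $C^r$-open and $C^r$-dense set, and that the top center exponent of a $C^r$-generic map is positive almost everywhere. We assume nothing about bunching, accessibility or periodic orbits. The same proof shows that the extremal center exponents are generically distinct among all conservative, and among all symplectic, partially hyperbolic diffeomorphisms with center dimension at least two.
\end{abstract}

\maketitle

\section{Introduction}

Uniformly hyperbolic systems, whose theory goes back to Smale \cite{Sm}, are well understood but far from dense. Pesin \cite{Pe77} showed that much of their ergodic theory survives for conservative diffeomorphisms that are \emph{non-uniformly hyperbolic}, meaning that at almost every point no Lyapunov exponent vanishes.

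How common this property is depends on the regularity. Bochi \cite{Bo} proved that a $C^1$-generic partially hyperbolic symplectic diffeomorphism with two-dimensional center is either Anosov or has zero center exponents. In this paper we show that the opposite happens in every regularity $r>1$. We begin with skew products.

Let $M$ be a closed connected Riemannian manifold with a smooth probability volume $m$. Let $f$ be a partially hyperbolic diffeomorphism preserving $m$, with splitting $TM=E^s\oplus E^c\oplus E^u$ (see section \ref{s.prelim}). Its extremal center exponents
\[
\lambda^+(x)=\lim_{j\to\infty}\frac1j\log\norm{Df^j|_{E^c(x)}},\qquad
\lambda^-(x)=-\lim_{j\to\infty}\frac1j\log\norm{(Df^j|_{E^c(x)})^{-1}}
\]
exist almost everywhere.

Suppose that $M$ is a smooth bundle with closed connected fibers. We call $f$ a \emph{partially hyperbolic skew product} if it permutes the fibers and $E^c$ is their tangent bundle. Let $SP^r(M)$ be the space of such maps of class $C^r$ that preserve $m$, with the $C^r$ topology. These maps preserve the conditional volumes of the fibers, so their center exponents add up to zero. Put $L(f)=\int\lambda^+\,dm$.

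Obata and Poletti \cite{OP} proved that, when the fibers are surfaces, $L>0$ on a $C^r$-open and $C^1$-dense subset of the center bunched elements of $SP^r(M)$. They obtained $C^r$-approximation for maps with an elliptic periodic point in a periodic fiber, and left open both $C^r$-density in general and fibers of higher dimension. We settle these two problems and remove the bunching hypothesis.

\begin{ltheorem}\label{t.A}
Let $r\in(1,\infty]$ and suppose that the fibers have dimension at least two. Then $L(f)>0$ for every $f$ in a $C^r$-open and $C^r$-dense subset of $SP^r(M)$. Moreover, $\lambda^-<0<\lambda^+$ almost everywhere for every $f$ in a $C^r$-residual subset.
\end{ltheorem}

The fibration turns out to be unnecessary.

\begin{ltheorem}\label{t.B}
Let $r\in(1,\infty]$. Consider either all volume preserving or all symplectic partially hyperbolic $C^r$-diffeomorphisms of $M$ with $\dim E^c\ge2$. In each of these spaces, $\int(\lambda^+-\lambda^-)\,dm>0$ on a $C^r$-open and $C^r$-dense subset, and $\lambda^+>\lambda^-$ almost everywhere on a $C^r$-residual subset.
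\end{ltheorem}

In the symplectic case $\lambda^-=-\lambda^+$, so we obtain the following.

\begin{corollary}\label{c.nuh}
Let $r\in(1,\infty]$. Non-uniform hyperbolicity is $C^r$-generic among conservative partially hyperbolic skew products with surface fibers, and among partially hyperbolic symplectic diffeomorphisms with two-dimensional center.
\end{corollary}

By Bochi's theorem, the symplectic statement is false for $r=1$. Our method also gives information on ergodicity.

\begin{ltheorem}\label{t.C}
Each of the three spaces in theorems \ref{t.A} and \ref{t.B} contains a $C^r$-dense set of maps for which $m$ has finitely many ergodic components and $\lambda^+>\lambda^-$ almost everywhere.
\end{ltheorem}

The closest earlier result outside the skew product setting is due to Marin \cite{Ma}. She proved that a symplectic map with two-dimensional center is $C^r$-approximated by non-uniformly hyperbolic ones, provided that it is accessible, satisfies pinching and bunching inequalities, and has a periodic point. Liang, Marin and Yang \cite{LMY} obtained openness and a volume preserving version. Avila and Viana \cite{AV} and Chakraborty and Viana \cite{CV} deduce distinct exponents from the topology of the center leaves, for accessible center bunched systems. Barrientos and Malicet \cite{BM} proved $C^r$-density for random products in any dimension, under an ergodicity assumption. Open classes with distinct center exponents, defined by expansion on average and a bunching condition, are studied by Carrasco, Obata, Saghin and Yang \cite{COSY}.

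Like \cite{OP,Ma,LMY}, we use the invariance principle of Ledrappier \cite{Le} (see also \cite{AV,ASV}), and we get openness by passing to the limit in holonomy invariant measures. The observation that equal exponents can replace bunching is due to Viana \cite{Vi}; see also \cite{ABW}.

The new ingredient is the perturbation, which is random and takes place at all points and all scales. Almost surely, on the bundle of center frames, a function invariant by stable holonomies and a function invariant by unstable holonomies are then nearly orthogonal if their supports have small measure (proposition \ref{p.main}). This rules out the structures given by the invariance principle. Random perturbations were used to obtain transversality in partially hyperbolic dynamics by Tsujii \cite{Ts} and by Leguil and Zhang \cite{LZ}. Our use of the noncommutative Khintchine inequality to bound a random operator follows Rudelson \cite{Ru}, and the estimate is analogous to the expansion of random Cayley graphs \cite{AR}.

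\section{Preliminaries and precise statements}\label{s.prelim}

\subsection{Partial hyperbolicity and restatement of theorems \ref{t.A} and \ref{t.B}}
A diffeomorphism $f$ is \emph{partially hyperbolic} if there are an invariant splitting $TM=E^s\oplus E^c\oplus E^u$ and a Riemannian metric such that, for unit vectors $v^*\in E^*(x)$,
\[
\norm{Df v^s}<\min\{1,\norm{Df v^c}\}\le\max\{1,\norm{Df v^c}\}<\norm{Df v^u}.
\]
We write $E^{cs}=E^s\oplus E^c$ and $E^{cu}=E^c\oplus E^u$. Fix the dimensions $d_s,d_u\ge1$ and $d_c\ge2$ of the bundles, and let $n=\dim M$. We treat three settings at once, each with its own \emph{admissible} diffeomorphisms.
\begin{itemize}
\item[(F)] There is a smooth bundle $\pi:M\to\tM$ with closed connected fibers. Admissible maps preserve $m$ and permute the fibers, and we require $E^c=\ker D\pi$.
\item[(V)] Admissible maps preserve $m$.
\item[(S)] Admissible maps preserve a symplectic form $\omega$, whose normalized volume is $m$, and $d_s=d_u$. Then $E^{cs}=(E^s)^\omega$ and $E^{cu}=(E^u)^\omega$, so $E^c$ is symplectic \cite[section 4]{BV}.
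\end{itemize}
In (V) and (S) we put $\tM=M$ and $\pi=\mathrm{id}$. In all cases $d_*(x,y)=d(\pi x,\pi y)$.

Let $\cC^r$ be the space of admissible partially hyperbolic $C^r$-diffeomorphisms, where non-integer $r$ refers to the H\"older norm. It is open among admissible maps, and it is a metrizable Baire space. For $g\in\cC^r$ let
\[
Z(g)=\{x:\lambda^+(x)=\lambda^-(x)\}.
\]

\begin{theorem}\label{t.main}
For every $r\in(1,\infty]$ and $\delta>0$, the set $\{g\in\cC^r: m(Z(g))<\delta\}$ contains an open and dense subset of $\cC^r$.
\end{theorem}

Theorems \ref{t.A} and \ref{t.B} follow by taking $\delta=1$, and by intersecting over $\delta=1/j$.

\subsection{Foliations and boxes}
Fix $f\in\cC^r$ and $0<\alpha\le\min\{1,r-1\}$. Let $\cU$ be the set of $g\in\cC^r$ that are sufficiently $C^1$-close to $f$ and have $C^{1+\alpha}$-norm less than twice that of $f$. It is a neighborhood of $f$. The letter $C$ denotes positive constants, uniform on $\cU$, that may change from line to line. Every statement about stable objects has an unstable counterpart, obtained by considering $g^{-1}$.

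We recall some standard facts \cite{PS,Pe04}. After decreasing $\alpha$, the invariant bundles of $g\in\cU$ are uniformly $\alpha$-H\"older. The bundles and the local stable leaves $W^s_{loc}(x)$ depend continuously on $(g,x)$. There is $\lambda<1$ such that, for $y,z\in W^s_{loc}(x)$,
\begin{equation}\label{e.leaf}
d(g^jy,g^jz)\le C\lambda^jd(y,z)\quad (j\ge0),\qquad d(y,z)\le Cd_*(y,z).
\end{equation}
By the Hopf argument, every invariant set agrees almost everywhere with a union of stable leaves.

A \emph{box} is a small chart onto a neighborhood of $[-4h,4h]^n\subset\R^{d_s}\times\R^{d_c}\times\R^{d_u}$, in which $m$ is a multiple of Lebesgue measure and $E^s,E^c,E^u$ are very close to the three factors. In (F) we ask that the fibers be parallel to $\R^{d_c}$. In (S) we ask that $\omega$ be constant, with $\R^{d_s}$ and $\R^{d_u}$ isotropic and orthogonal to $\R^{d_c}$. The \emph{core} of the box is $[-h,h]^n$. We fix finitely many boxes whose cores cover $M$. Shrinking $\cU$, they serve for all $g\in\cU$.

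For $t\in T^s=[-3h,3h]^{d_c+d_u}$, the \emph{stable plaque} $t$ is the piece of stable leaf through $(0,t)$ which is a graph over $[-3h,3h]^{d_s}$. We denote its point over $a$ by $x(t,a)$. The plaques have slope at most $1/10$ and cover $[-2h,2h]^n$. The boxes are so small that each plaque lies in the local leaf of each of its points.

The map $(t,a)\mapsto x(t,a)$ is absolutely continuous, with Jacobian in $[C^{-1},C]$. We need the following more precise form of this fact:
\begin{equation}\label{e.jac}
\parbox{0.84\textwidth}{the holonomy along stable plaques between two planes $\{a=\mathrm{const}\}$ at distance $\rho$ has Jacobian $1+O(\rho^\alpha)$.}
\end{equation}
Indeed, this Jacobian is the infinite product of the ratios of the Jacobians of $g$ along the iterates of the two tangent planes. The distances $\delta_j$ between these iterates satisfy $\delta_0\le C\rho$ and $\delta_{j+1}\le\kappa\delta_j+C(\lambda^j\rho)^\alpha$ for some $\kappa<1$. Hence the logarithm of the product is $O(\rho^\alpha)$.

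\subsection{Flags and frames}
Let $G=\mathrm{PGL}(d_c,\R)$ in (F) and (V), and $G=\mathrm{Sp}(d_c,\R)/\{\pm1\}$ in (S). This group is unimodular. A \emph{frame} of a $d_c$-dimensional space is an isomorphism from $\R^{d_c}$ onto it, up to a scalar. In (S) we only consider symplectic isomorphisms, up to sign. The bundle of frames of $E^c$ carries the product of $m$ and Haar measure.

An \emph{unstable flag} at $y$ is a pair $\fu=(E\subset E')$ of subspaces of $T_yM$ of dimensions $d_u$ and $d_u+d_c$. We require $E'=E\oplus\ker D\pi$ in (F) and $E'=E^\omega$ in (S). Stable flags $\fs=(F\subset F')$ are defined in the same way. A map $g\in\cU$ has the flags $\fu_g=(E^u\subset E^{cu})$ and $\fs_g=(E^s\subset E^{cs})$.

For flags in general position, $E'\cap F'$ projects isomorphically onto both $E'/E$ and $F'/F$, and so identifies them. In a box we only use flags close to the coordinate flags. Taking for $\fs$ the coordinate flag identifies $E'/E$ with $\R^{d_c}$, and taking for $\fu$ the coordinate flag identifies $F'/F$ with $\R^{d_c}$. The identification $E'/E\to F'/F$ then becomes an element $\Theta(\fs,\fu)\in G$, which is a smooth function of the flags. Thus a frame of $E^c(x)$ has a \emph{stable coordinate} $P\in G$ and an \emph{unstable coordinate} $P'\in G$, related by
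\begin{equation}\label{e.theta}
P=\Theta(\fs_g(x),\fu_g(x))\,P'.
\end{equation}

Let $\fX$ be the manifold of triples consisting of a point $y$, an unstable flag $(E\subset E')$ at $y$, and a frame of $E'/E$. In a box it has coordinates $(y,\fu,P')$. A smooth admissible map $\varphi$ induces a map $\hat\varphi$ of $\fX$. A smooth vector field $X$ is \emph{admissible} if its flow is, and then it lifts to a field $\hat X$ on $\fX$.

\begin{lemma}\label{l.fields}
There is $N_0$ such that, for every $p\in\tM$ and every small $\ell$, there are admissible fields $X_1,\dots,X_{N_0}$ supported in $\pi^{-1}B(p,2\ell)$ with the following properties.
\begin{enumerate}
\item $\norm{X_i}_{C^l}\le C_l\,\ell^{-l}$ for every $l\ge0$.
\item If $w\in\fX$ lies over a point $y$ with $d(\pi y,p)\le\ell$, then the map $\R^{N_0}\to T_w\fX$ given by $b\mapsto\sum b_i\hat X_i(w)$ is onto. This map and a right inverse are bounded independently of $p$ and $\ell$, for $w$ in a given compact set.
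\end{enumerate}
\end{lemma}

\begin{proof}
In (V) and (S), use volume preserving or Darboux coordinates centered at $p$, obtained by translation from a finite atlas. The affine admissible maps act on $\fX$ with open orbits (in (S) this is Witt's theorem). So a basis of affine admissible fields satisfies (2). Each of these fields is given by an $(n-2)$-form or a Hamiltonian, polynomial of degree at most two and vanishing at $p$. Multiply this potential by a cutoff $\chi$ at scale $\ell$ that equals $1$ on $B(p,3\ell/2)$.

In (F), Moser's theorem with parameters gives local trivializations of the bundle in which $m$ is a product. Let $z_i$ be volume preserving coordinates on the base, centered at $p$. Take the fields just constructed on the base, together with the vertical fields $\chi Y$ and $\chi z_iY$. Here $Y$ runs over a finite family of divergence free fields on the fiber whose $1$-jets span all divergence free $1$-jets at each point. We obtain in this way all $1$-jets whose linear part is block triangular with traceless diagonal blocks. These span $T_w\fX$.
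\end{proof}

\section{Holonomies and the invariance principle}

\subsection{Holonomies}
For $g\in\cU$ write $A^j(x)=Dg^j|_{E^c(x)}$ and
\[
\beta_j(x)=\log\big(\norm{A^j(x)}\,\norm{A^j(x)^{-1}}\big).
\]
Fix $\theta>0$ with $e^\theta\lambda^\alpha<1$.

\begin{definition}
A subset $W$ of a local stable leaf is \emph{$R$-regular} if $\norm{A^j(x)}\,\norm{A^j(y)^{-1}}\le Re^{\theta j}$ for all $x,y\in W$ and $j\ge0$.
\end{definition}

Embed $M$ in a Euclidean space. For nearby points $x,y$, let $J_{x,y}:E^c(x)\to E^c(y)$ be the orthogonal projection. For $x,y$ in an $R$-regular set we define the \emph{holonomy}
\begin{equation}\label{e.hol}
H_{x,y}=\lim_{j\to\infty}A^j(y)^{-1}J_{g^jx,g^jy}A^j(x).
\end{equation}
By H\"older continuity, consecutive terms differ by at most $CR(e^\theta\lambda^\alpha)^j$. So the limit exists, is reached at this rate, and has norm at most $CR$.

The same estimate shows that the limit is unchanged if $J_{x,y}$ is modified by $O(d(x,y)^\alpha)$. It follows that
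\[
H_{y,z}H_{x,y}=H_{x,z},\qquad H_{gx,gy}A^1(x)=A^1(y)H_{x,y},
\]
that holonomies are respected by smooth conjugacies, and that they are symplectic in (S). For fixed $R$, regularity is a closed condition and the convergence in \eqref{e.hol} is uniform. Hence $H_{x,y}$ is continuous in $(g,x,y)$ on the set where $\{x,y\}$ is $R$-regular.

\begin{lemma}\label{l.block}
For every $N\ge1$ there is $R(N)$ such that, for every $g\in\cU$,
\[
m\{x\in Z(g): W^s_{loc}(x)\text{ is not }R(N)\text{-regular}\}\le\frac1{\theta N}\int_{Z(g)}\beta_N\,dm .
\]
The same bound holds for unstable leaves.
\end{lemma}

\begin{proof}
By the maximal ergodic theorem for $g^N$, outside a subset of $Z(g)$ of at most this measure we have $\sum_{j<k}\beta_N(g^{jN}x)\le\theta Nk$ for all $k\geq1$. If $y\in W^s_{loc}(x)$, then
\[
\norm{A^N(g^{jN}y)^{\pm1}}\le(1+C_N\lambda^{\alpha j})\norm{A^N(g^{jN}x)^{\pm1}}.
\]
Since $\prod_j(1+C_N\lambda^{\alpha j})<\infty$, the leaf is $R(N)$-regular. For $g^{-1}$ the function $\beta_N$ is replaced by $\beta_N\circ g^{-N}$, which has the same integral over $Z(g)$.
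\end{proof}

The right hand side tends to $0$ as $N\to\infty$. So almost every point of $Z(g)$ has $R$-regular local leaves for some $R$.

The next lemma says that stable objects hardly feel a perturbation that their orbit meets only after a long time.

\begin{lemma}\label{l.local}
There are $\kappa<1$ and $C_1$ with the following property. Let $g,g'\in\cU$, let $x$ be a point of a box, and let $\rho$ be small. Suppose that $g=g'$ on $B(g^jx,C_1\rho)$ for $0\le j<\tau$. Let $y$ and $y'$ be points of the local stable leaves of $x$ for $g$ and $g'$, with the same coordinate in $\R^{d_s}$, and with $|y-x|_\infty,|y'-x|_\infty\le 2\rho$. Then
\[
|y-y'|+d(\fs_g(y),\fs_{g'}(y'))\le C\kappa^\tau .
\]
If $\{x,y\}$ is $R$-regular for $g$ and $\{x,y'\}$ is $R$-regular for $g'$, then the two holonomies, written in stable coordinates, differ by at most $CR\kappa^\tau$.
\end{lemma}

\begin{proof}
We allow $\kappa<1$ to increase during the proof. For $C_1$ large, \eqref{e.leaf} keeps the orbits of $y$ and $y'$ inside the balls. So $g$ and $g'$ agree along them up to time $\tau$.

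Work in exponential charts along the orbit of $x$. By domination there are continuous functions $\nu_1<\nu_2$ such that, at step $j$, the distances from both orbits to that of $x$ are multiplied by at most $\nu_1(g^jx)$. On the other hand, the difference of the two orbits starts in a narrow invariant cone around $E^{cu}$, and its length is multiplied by at least $\nu_2(g^jx)$. Comparing at time $\tau$ gives $|y-y'|\le C(\max\nu_1/\nu_2)^\tau$.

At the points $g^jx$ and $g^jy$, the stable flags of $g$ and $g'$ are pullbacks, by the same linear map $Dg^{\tau-j}$, of subspaces in the same cones. So they are $C\kappa^{\tau-j}$-close. Together with H\"older continuity, this proves the first claim.

The limit \eqref{e.hol} can be computed on $E^{cs}/E^s$, realized as the orthogonal complement of $E^s$ in $E^{cs}$, since this only changes $J$ by $O(d^\alpha)$. Its $j$-th term is then a product of $2j+1$ bounded linear maps. Each of them is a Lipschitz function of $Dg$ and $\fs_g$ at points $g^ix,g^iy$ with $i\le j$. For $j\le\tau/2$, the $j$-th terms for $g$ and $g'$ therefore differ by at most $C^{j+1}\kappa^{\alpha\tau/2}$. Each is within $CR(e^\theta\lambda^\alpha)^j$ of its limit. Take for $j$ the integer part of a small fixed multiple of $\tau$.
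\end{proof}

\subsection{The invariance principle}
We use the following form of Ledrappier's theorem.

\begin{theorem}[\cite{Le}; see also {\cite[section 3]{Vi}}]\label{t.led}
Let $T$ be an automorphism of a Lebesgue probability space. Let $\mathcal B$ be a $\sigma$-algebra such that $T^{-1}\mathcal B\subset\mathcal B$ and the $\sigma$-algebras $T^j\mathcal B$ generate. Let $A$ be a $\mathcal B$-measurable function into $\mathrm{GL}(d,\R)$, with $\log\norm{A^{\pm1}}$ integrable, whose extremal exponents agree almost everywhere. Then every invariant probability of the projective cocycle that projects to the given measure has a $\mathcal B$-measurable disintegration.
\end{theorem}

For $g\in\cU$, the Krylov--Bogolyubov argument gives a $Dg$-invariant measure $\hm$ on the projective bundle $\PP E^c$ that projects to $m|_{Z(g)}$. Let $\hm_x$ be its disintegration.

\begin{proposition}\label{p.inv}
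There is a full measure subset $Z'$ of $Z(g)$ such that $\hm_y=(H_{x,y})_*\hm_x$ whenever $x,y\in Z'$ and $y\in W^s_{loc}(x)$. The same holds for unstable leaves.
\end{proposition}

\begin{proof}
Take a finite partition $\mathcal A$ of $M$ with small diameter and piecewise smooth boundaries. Following \cite{LS}, put
\[
\xi(x)=\{y\in W^s_{loc}(x): g^jy\in\mathcal A(g^jx)\text{ for all }j\ge0\}.
\]
This is a measurable partition, and $g\xi(x)\subset\xi(gx)$.

The set $K_R=\{x\in Z(g):\xi(x)\text{ is }R\text{-regular}\}$ is a union of atoms modulo zero. Let $T$ be the first return map to $K_R$. The return time is constant on atoms, so $T\xi(x)\subset\xi(Tx)$. The diameters of the atoms of $T^j\xi$ tend to zero.

Choose measurably one point in each atom and an orthonormal basis of $E^c$ at that point, and transport the basis to the whole atom by holonomy. This trivialization and its inverse are bounded by $CR$. In it, the induced cocycle is constant on atoms. It is log-integrable by Kac's formula, and its extremal exponents agree. By theorem \ref{t.led}, $\hm_y=(H_{x,y})_*\hm_x$ for $x,y$ in the same atom and outside a null set. The sets $K_R$ exhaust $Z(g)$, so this holds on an invariant full measure subset of $Z(g)$.

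Finally, by the Borel--Cantelli lemma, almost every $x$ satisfies $d(g^jx,\partial\mathcal A)\ge j^{-2}$ for all large $j$. For such $x$ and any $y\in W^s_{loc}(x)$ we have $g^jy\in\xi(g^jx)$ for large $j$. The proposition follows from the equivariance of $\hm_x$ and $H$.
\end{proof}

In a box, almost every stable plaque is either almost contained in $Z(g)$ or almost disjoint from it. For plaques of the first kind, the proposition and Fubini's theorem give a measurable family of probabilities $\mu^s_t$ on $\PP E^c(x(t,0))\simeq\PP^{d_c-1}$ such that
\begin{equation}\label{e.mut}
\hm_{x(t,a)}=(H_{x(t,0),x(t,a)})_*\mu^s_t\quad\text{for almost every }(t,a).
\end{equation}

\section{The random perturbation}\label{s.random}

Let $\ell_k=2^{-k}$ and $\eps_k=2^{-k^2}$. For each large $k$, fix a maximal $\ell_k$-separated set $\mathcal N_k\subset\tM$. For $p\in\mathcal N_k$, let $X_{k,p,i}$ be the fields of lemma \ref{l.fields} at scale $\ell_k$. Let $b=(b_{k,p})$ be a family of independent random vectors in $\R^{N_0}$, all with the same smooth density supported in the unit ball. Let $\varphi_k$ be the time one map of
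\[
\eps_k\sum_{p\in\mathcal N_k}\sum_i b_{k,p,i}\,X_{k,p,i}.
\]
The supports have bounded overlap, so $\norm{\varphi_k-\mathrm{id}}_{C^l}\le C_l\,\eps_k\ell_k^{-l}$ for every $l$. Hence the compositions $\varphi_k\circ\dots\circ\varphi_{k_0}$ converge in $C^\infty$ as $k\to\infty$. The limit is admissible, and it tends to the identity as $k_0\to\infty$, uniformly in $b$. Define
\[
g_b=\lim_{k\to\infty}\varphi_k\circ\dots\circ\varphi_{k_0}\circ f .
\]
If $k_0$ is large, all the maps $g_b$ lie in any prescribed $C^r$-neighborhood of $f$.

Fix an exhaustion of $G$ by compact neighborhoods $G_R$ of the identity, $R\in\mathbb N$. Given a box, $R\in\mathbb N$ and $U\in L^2(T^s\times G_R)$, we define a function $u$ on the frames of $E^c$. If the plaque $t$ is $R$-regular, then $u$ takes the value $U(t,P)$ on the frame at $x(t,0)$ with stable coordinate $P\in G_R$, and on all its images by holonomy along the plaque. On all other frames $u=0$. We call $u$ a \emph{stable function}, and we define \emph{unstable functions} $v$ in the same way.

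Fix a Lipschitz function $0\le\zeta\le1$, equal to $1$ on the core and compactly supported in $(-2h,2h)^n$. Integrating over the frame bundle, put
\[
I(u,v)=\int\zeta\,u\,v .
\]

\begin{proposition}\label{p.main}
For almost every $b$, the map $g_b$ has the following property. For every box, every $R$ and every $\eta>0$ there is $C_\eta$ such that all stable functions $u$ and unstable functions $v$ satisfy
\begin{equation}\label{e.main}
|I(u,v)|\le\eta\norm{u}_2\norm{v}_2+C_\eta\norm{u}_1\norm{v}_1 .
\end{equation}
The same inequality holds for $L^2$ functions $u,v$ on the box that are constant on stable and on unstable plaques, respectively.
\end{proposition}

We postpone the proof to section \ref{s.proof}, and call such a map $g_b$ \emph{typical}. The following consequence takes the place of the pinching and twisting criterion of \cite{OP}.

\begin{lemma}\label{l.nofield}
Let $g$ be typical, and fix a box and $R$. Let $\cO$ be either the space of probabilities on $\PP^{d_c-1}$ or the Grassmannian of $e$-planes in $\R^{d_c}$, with $0<e<d_c$. Let $o^s:T^s\to\cO$ and $o^u:T^u\to\cO$ be measurable. Transport them by holonomy along the $R$-regular stable and unstable plaques, respectively. Then the set $Y$ of points of the core where both transported objects are defined and coincide has measure zero.
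\end{lemma}

\begin{proof}
The identity component of $G$ fixes no point of $\cO$. So each stabilizer is a closed subgroup of smaller dimension, and has zero Haar measure. Hence, for every $o\in\cO$, the image of Haar measure under $P\mapsto P^{-1}o$ has no atoms.

Holonomies along $R$-regular plaques are bounded. So there is $R'\ge R$ such that every frame over $Y$ with stable coordinate in $G_1$ is transported into $G_{R'}$ along both of its plaques. Let $\{O_j\}$ be a finite Borel partition of the compact metric space $\cO$. Let $u_j$ be the stable function, with constant $R'$, given by the indicator of $\{(t,P):P^{-1}o^s(t)\in O_j\}$. Define $v_j$ in the same way from $o^u$.

At each of the frames over $Y$ just mentioned, $u_j=v_j=1$ for some $j$. Therefore $\sum_jI(u_j,v_j)\ge m(Y)/C$. Since $\norm{u_j}_2^2=\norm{u_j}_1$ and $\sum_j\norm{u_j}_1\le C$, and likewise for $v_j$, inequality \eqref{e.main} gives
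\[
m(Y)\le C\eta+CC_\eta\max_j\norm{u_j}_1 ,
\]
with $C$ independent of $\eta$ and of the partition. By the absence of atoms and dominated convergence, $\max_j\norm{u_j}_1\to0$ as the diameter of the partition tends to zero. Now let $\eta\to0$.
\end{proof}

\section{The proof of theorems \ref{t.A} and \ref{t.B}}

\begin{lemma}\label{l.dense}
If $g$ is typical, then $m(Z(g))=0$.
\end{lemma}

\begin{proof}
Otherwise, for some box and some $R$, a positive measure set of points of $Z(g)$ in the core have $R$-regular stable and unstable plaques. By \eqref{e.mut} and its unstable version, the transports of $\mu^s_t$ and $\mu^u_t$ both equal $\hm_x$ at almost all of these points. This contradicts lemma \ref{l.nofield}.
\end{proof}

For $g\in\cU$, let $Z_R(g)$ be the set of points of $Z(g)$ whose local stable and unstable leaves are both $R$-regular.

\begin{lemma}\label{l.open}
Let $g$ be typical and let $g_i\to g$ in $\cU$. Then $m(Z_R(g_i))\to0$ for every $R$.
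\end{lemma}

\begin{proof}
Suppose not. Passing to a subsequence, there is a box whose core meets $Z_R(g_i)$ in a set $Y_i$ of measure bounded away from zero. Let $\hm_i$ be an invariant measure on $\PP E^c_{g_i}\subset\PP TM$ projecting to $m|_{Z(g_i)}$. Let $\hm_i'$ be its restriction over $Y_i$.

Define a measure on $T^s\times\PP^{d_c-1}$ by $\mu^s_i=\int\delta_t\times\mu^s_{i,t}\,dt$. Here $\mu^s_{i,t}$ is given by \eqref{e.mut}, and the integral is over the $R$-regular plaques of $g_i$ that are almost contained in $Z(g_i)$. Let $\hm^s_i$ be the image of $\mu^s_i\times da$ under transport by holonomy from $x(t,0)$ to $x(t,a)$. Since the Jacobian of $(t,a)\mapsto x(t,a)$ is bounded, $\hm'_i\le C\hm_i^s$. Define $\mu_i^u$ and $\hm^u_i$ in the same way.

Pass to a subsequence along which all these measures converge, and denote the limits by dropping the index $i$. A limit of $R$-regular plaques of $g_i$ is an $R$-regular plaque of $g$, and the holonomies converge. So $\mu^s=\int\delta_t\times\mu^s_t\,dt$ is carried by $R$-regular plaques of $g$, and $\hm^s$ is the transport of $\mu^s\times da$ by the holonomies of $g$. The same holds for $\hm^u$. Moreover,
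\begin{equation}\label{e.dom}
\hm'\ne0,\qquad \hm'\le\hm,\qquad \hm'\le C\hm^s,\qquad \hm'\le C\hm^u .
\end{equation}
All these measures have absolutely continuous projections, and we disintegrate them with respect to $m$.

The measure $\hm$ is $Dg$-invariant and carried by $\PP E^c_g$. By Birkhoff's theorem, $\hm$-almost every direction has the same forward and backward exponent. It therefore lies in an Oseledets subspace of $E^c$. These subspaces are proper, by lemma \ref{l.dense}.

Consequently, for almost every $x$ with $\hm'_x\neq0$, there is a subspace $V_x$ of minimal dimension $e(x)$ such that $\hm'_x(\PP V_x)>0$, and $e(x)<d_c$. By minimality, $e(x)$ independent samples of $\hm'_x|_{\PP V_x}$ span $V_x$ almost surely. By \eqref{e.dom}, there are $e<d_c$ and a positive measure set of points $x$ of the core with the following property: with positive probability, $e$ independent samples of $\hm^s_x$ and $e$ independent samples of $\hm^u_x$ span the same $e$-plane. (To sample a finite measure, we first normalize it.)

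Realize $e$ independent samples of $\mu^s_t$ as measurable functions of $t$ and of a uniform variable $\gamma\in[0,1]$. Let $o^s_\gamma(t)$ be their span if it has dimension $e$, and a fixed $e$-plane otherwise. Define $o^u_{\gamma'}$ similarly. By Fubini's theorem there is a pair $(\gamma,\gamma')$ for which the transports of $o^s_\gamma$ and $o^u_{\gamma'}$ coincide on a set of positive measure. This contradicts lemma \ref{l.nofield}.
\end{proof}

\begin{proof}[Conclusion of the proof of theorem \ref{t.main}]
The function
\[
\Lambda(g)=\int(\lambda^+-\lambda^-)\,dm=\inf_N\frac1N\int\beta_N\,dm
\]
is upper semicontinuous on the Baire space $\cC^r$, so its continuity points are dense. Let $f$ be one of them, with the corresponding $\cU$ and $\theta$. It suffices to find open sets on which $m(Z(\cdot))<\delta$ arbitrarily close to $f$.

By continuity at $f$, there are $N$ and an arbitrarily small open neighborhood $\mathcal V\subset\cU$ of $f$ such that
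\[
\frac1N\int\beta_N\,dm<\Lambda(g)+\frac{\theta\delta}4\quad\text{for all }g\in\mathcal V .
\]
By subadditivity, the integral of $\beta_N/N$ over the invariant set $M\setminus Z(g)$ is at least $\Lambda(g)$. So its integral over $Z(g)$ is less than $\theta\delta/4$. With $R=R(N)$, lemma \ref{l.block} gives
\[
m(Z(g))\le m(Z_R(g))+\delta/2\quad\text{for all }g\in\mathcal V .
\]
Take $k_0$ large and a typical map $g_b\in\mathcal V$. By lemma \ref{l.open}, we have $m(Z_R(g))<\delta/2$ for all $g$ in a neighborhood of $g_b$. On this neighborhood $m(Z(g))<\delta$.
\end{proof}

\section{The proof of theorem \ref{t.C}}

Every $f\in\cC^r$ is approximated by typical maps $g$, and these satisfy $m(Z(g))=0$ by lemma \ref{l.dense}. Let $Y$ be a $g$-invariant set. In each box, $1_Y$ agrees almost everywhere with a function constant on stable plaques, and with a function constant on unstable plaques. Applying the last part of proposition \ref{p.main} and summing over the boxes, we get
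\[
m(Y)\le C\eta\,m(Y)+CC_\eta\,m(Y)^2 .
\]
Choose $\eta$ with $C\eta\le1/2$. Then every invariant set of positive measure has measure at least $(2CC_\eta)^{-1}$. So $m$ has finitely many ergodic components. \qed

\section{Stable and unstable functions are almost orthogonal}\label{s.proof}

In this section we prove proposition \ref{p.main}. There are countably many choices of a box and of $R$, so we fix one. Constants may now depend on $R$, but not on $k$ or $b$. All the frames that occur stay in a fixed compact set.

\subsection{Two auxiliary facts}

\begin{lemma}\label{l.rec}
Let $g\in\cU$, $j\ge1$ and $\rho>0$. In each local stable leaf, the set $\{x: d_*(g^jx,x)\le\rho\}$ has diameter at most $C\rho$, with $C$ independent of $j$.
\end{lemma}

\begin{proof}
If $x,y$ belong to this set, then \eqref{e.leaf} gives
\[
d(x,y)\le Cd_*(x,y)\le 2C\rho+C^2\lambda^jd(x,y).
\]
This settles the case $j\ge j_0$, for a fixed $j_0$. If $j<j_0$, the set is contained in the one defined by $jj_0$ and $C\rho$, because $g$ is Lipschitz for $d_*$.
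\end{proof}

Let $\norm{\cdot}_{S_\nu}$ be the Schatten norm of exponent $\nu$. It dominates the operator norm, and $\nu=2$ gives the Hilbert--Schmidt norm. We use the noncommutative Khintchine inequality \cite{LP,Bu}. It states that, for finitely many Hilbert--Schmidt operators $T_p$ between two Hilbert spaces, independent uniform signs, and $\nu\ge2$,
\begin{equation}\label{e.kh}
\EE\Big\|\sum\pm T_p\Big\|_{S_\nu}\le C\sqrt\nu\,\max\Big\{\Big\|\big(\sum T_pT_p^*\big)^{1/2}\Big\|_{S_\nu},\Big\|\big(\sum T_p^*T_p\big)^{1/2}\Big\|_{S_\nu}\Big\},
\end{equation}
where $C$ is absolute.

\subsection{Reduction to one scale}
For small $\sigma$, let $\chi_\sigma$ and $\chi'_\sigma$ be smooth probability densities on $\R^n$ and $G$. We take them supported in the $\sigma$-balls about the identity, with $C^1$-norms at most $\sigma^{-C}$. For $z=(x,\fs,P)$ and $w=(y,\fu,P')$, put
\[
K_\sigma(z,w)=\chi_\sigma(x-y)\,\chi'_\sigma\big(P^{-1}\Theta(\fs,\fu)P'\big).
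\]
However $\fs$ depends on $x$ and $\fu$ depends on $y$, the integral of $K_\sigma$ in $(x,P)$ is $1$, and so is its integral in $(y,P')$. By Schur's test, $K_\sigma$ is then the kernel of a bilinear form of norm at most $1$ on $L^2$. This remains true, up to a constant, after changes of variables with bounded Jacobian.

Let $D=\dim\fX$ and $\sigma_k=\eps_k^{D+2}$. For $g=g_b$ define
\[
I_k(u,v)=\iint\zeta(x)\,u(z)\,v(w)\,K_{\sigma_k}(z,w).
\]
Here $z=(x,\fs_g(x),P)$ and $w=(y,\fu_g(y),P')$ run over the frames of $E^c$, in stable and unstable coordinates respectively. By \eqref{e.theta} and the continuity of the flags, $K_{\sigma_k}$ is an approximate identity. Thus $I_k(u,v)\to I(u,v)$ for each pair $(u,v)$.

Let $\norm{I_{k+1}-I_k}$ be the norm of this bilinear form on stable and unstable functions of $g_b$, with their $L^2$-norms. It is a supremum over a countable family of Borel functions of $b$.

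\begin{lemma}\label{l.scale}
There is $\gamma>0$ such that $\EE\norm{I_{k+1}-I_k}\le C2^{-\gamma k}$ for all large $k$.
\end{lemma}

This lemma implies \eqref{e.main}. Indeed, almost surely $\sum_k\norm{I_{k+1}-I_k}<\infty$, so $\norm{I-I_k}\le\eta$ for some $k$. Since $K_{\sigma_k}$ is bounded, $|I_k(u,v)|\le C_\eta\norm u_1\norm v_1$.

\subsection{Proof of lemma \ref{l.scale}}
Fix a large $k$ and write
\[
\ell=\ell_k,\quad \eps=\eps_k,\quad \rho=\ell^{1/(4n)},\quad \tau=k^3,\quad \Delta=K_{\sigma_{k+1}}-K_{\sigma_k},\quad b_p=b_{k,p}.
\]
On the relevant compact sets, $\Delta$ and its Lipschitz constant are at most $2^{Ck^2}$.

Write $g=\Phi\circ g_-$, where $g_-=\varphi_{k-1}\circ\dots\circ\varphi_{k_0}\circ f$ and $\Phi=\psi\circ\varphi_k$. Here $\psi$ is the composition of the $\varphi_j$ with $j>k$. The maps $\Phi$ and $\psi$ move points by at most $C\eps$, and they are bounded in every $C^l$. Put
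\[
\tg=\Phi^{-1}\circ g\circ\Phi=g_-\circ\Phi\in\cU,\qquad \tv=v\circ\hat\Phi .
\]
The function $\tv$ is defined on the center frames of $\tg$ and is invariant by its unstable holonomies. Since $\Phi$ preserves $m$ and acts on frames by left translations,
\begin{equation}\label{e.diff}
(I_{k+1}-I_k)(u,v)=\iint\zeta(x)\,u(z)\,\tv(w)\,\Delta(z,\hat\Phi w),
\end{equation}
where now $w=(y,\fu_{\tg}(y),P')$.

Steps 1 to 4 show that, up to small errors, this integral depends on the coefficients $b_p$ near $x$ only through the explicit factor $\hat\Phi$. Step 5 estimates the resulting sum of independent operators.

\medskip
\noindent\emph{Step 1: short plaques.}
Let $Q(q,\rho)$ be the cube of center $q$ and side $2\rho$. Write $\zeta=\sum_q\zeta_q$, with at most $C\rho^{-n}$ points $q\in\rho\mathbb Z^n$. Each $\zeta_q$ is non-negative, supported in $Q(q,\rho)$, and has Lipschitz constant at most $C/\rho$.

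Fix $q$ and take it as the origin. For $t\in[-3\rho,3\rho]^{d_c+d_u}$, the \emph{short stable plaque} $t$ is the piece of stable leaf of $g$ through $(0,t)$ which is a graph over $[-2\rho,2\rho]^{d_s}$. In the rest of the proof, $x(t,a)$ denotes its point over $a$. Define short unstable plaques $y(t',a')$ in the same way, but for the map $\tg$.

Both families cover $Q(q,2\rho)$ and lie in $Q(q,4\rho)$. The term of \eqref{e.diff} corresponding to $\zeta_q$ only involves points $x,y\in Q(q,2\rho)$. The short plaques on which $u$ or $\tv$ does not vanish are $R'$-regular, with $R'=CR$. On these plaques, put
\[
\Psi(t,a,P)=\big(x(t,a),\,\fs_g(x(t,a)),\,H(t,a)P\big),
\]
where $H(t,a)\in G$ is the holonomy from $x(t,0)$ to $x(t,a)$ in stable coordinates. Define $\tilde\Psi(t',a',P')$ in the same way for $\tg$. The functions $U=u\circ\Psi$ and $V=\tv\circ\tilde\Psi$ do not depend on $a$ and $a'$.

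\medskip
\noindent\emph{Step 2: free coefficients and clear plaques.}
Choose $C_2$ such that $\pi Q(q,4\rho)\subset B(\pi q,(C_2-1)\rho)$. We call $b_p$ \emph{free} if $d(p,\pi q)\le C_2\rho$. The coefficients of other levels are never free. A change of the free coefficients does not change $g(x)$ if $d_*(g(x),q)>(C_2+1)\rho$. It does not change $\tg^{-1}(y)=\Phi^{-1}g_-^{-1}(y)$ if $d_*(\tg^{-1}(y),q)>(C_2+1)\rho$.

A short stable plaque is \emph{clear} if $d_*(g^jx(t,0),q)>C_3\rho$ for $1\le j\le\tau$. A short unstable plaque is clear if the same holds for $\tg^{-j}y(t',0)$. We take $C_3$ large compared with $C_1$ and $C_2$.

For a clear stable plaque, $g$ is then independent of the free coefficients on $B(g^jx(t,0),C_1\rho)$ for $0\le j<\tau$. The same is true of $\tg^{-1}$ along a clear unstable plaque. So being clear does not depend on the free coefficients, and lemma \ref{l.local} applies to any two choices of them.

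\medskip
\noindent\emph{Step 3: discarding the other plaques.}
Whatever $q$ is, a short stable plaque that is not clear lies in
\[
\mathrm{Rec}=\{x: d_*(g^jx,x)\le C\rho\text{ for some }1\le j\le\tau\}.
\]
By lemma \ref{l.rec}, $\mathrm{Rec}$ has measure at most $C\tau\rho$ in each full-size stable plaque of the box. The integral of $u^2$ over the frames at a point is constant along such a plaque. Hence $\norm{u1_{\mathrm{Rec}}}_2^2\le C\tau\rho\norm u_2^2$. In the same way, $\Phi$ sends the short unstable plaques that are not clear into the analogous set for $g^{-1}$, where $v$ satisfies the same bound.

The cubes $Q(q,4\rho)$ have bounded overlap. By Schur's test in each cube and the Cauchy--Schwarz inequality in $q$, we may therefore set $U=0$ and $V=0$ on the plaques that are not clear. This changes \eqref{e.diff} by at most $C(\tau\rho)^{1/2}\norm u_2\norm v_2$ in total.

Next we write each term in the variables $(t,a,P)$ and $(t',a',P')$ and replace the two Jacobians by $1$. By \eqref{e.jac} and the same argument, the total error is at most $C\rho^\alpha\norm u_2\norm v_2$.

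\medskip
\noindent\emph{Step 4: freezing the plaques.}
Fix $q$ and all the coefficients that are not free. Consider the clear stable plaques $t$ that are $R'$-regular for at least one value of the free coefficients. For each such $t$, these values form a compact set. Let $H_0(t,a)$ be the holonomy for the lexicographically smallest of them; this choice is Borel. Let $x_0(t,a)$ and $\fs_0(t,a)$ be the point and the flag obtained when the free coefficients are zero. Put
\[
\Psi_0(t,a,P)=\big(x_0(t,a),\,\fs_0(t,a),\,H_0(t,a)P\big).
\]
Let $\cH\subset L^2(dt\,da\,dP)$ be the space of functions that are independent of $a$ and supported on these $t$ and on our compact set of frames. Define $y_0$, $\tilde\Psi_0$ and $\tilde\cH$ in the same way for $\tg$.

None of these objects depends on the free coefficients, and $U\in\cH$, $V\in\tilde\cH$. By lemma \ref{l.local}, $\Psi$ and $\Psi_0$ are $C\kappa^\tau$-close on the support of $U$, and the same holds for $\tilde\Psi$ and $\tilde\Psi_0$ on the support of $V$. Define $T^q:\tilde\cH\to\cH$ by
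\[
\langle T^qV,U\rangle=\iint U\,V\,\zeta_q(x_0)\,\Delta\big(\Psi_0,\hat\Phi\tilde\Psi_0\big).
\]
The Lipschitz bounds for $\Delta$ and $\zeta_q$, together with step 3, give
\begin{equation}\label{e.reduce}
\norm{I_{k+1}-I_k}\le C\big((\tau\rho)^{1/2}+\rho^\alpha+2^{Ck^2}\kappa^\tau\big)+C\sum_q\norm{T^q}.
\end{equation}

\medskip
\noindent\emph{Step 5: a sum of independent operators.}
We claim that, conditionally on the coefficients that are not free,
\begin{equation}\label{e.claim}
\EE\norm{T^q}\le Ck(\ell/\rho)^{1/2}.
\end{equation}

Assign to each $(t',a')$, measurably, a point $p\in\mathcal N_k$ with $d(\pi y_0(t',a'),p)\le\ell$. The coefficient $b_p$ is free. Let $1'_p$ be the indicator of the pairs assigned to $p$, and let $T_p$ be defined like $T^q$, with the factor $1'_p$ inserted. Then $T^q=\sum_pT_p$.

The operator $T_p$ depends on a free coefficient $b_{p'}$ only if $d(p,p')\le4\ell$. Split $\mathcal N_k$ into a bounded number of classes, in each of which distinct points are more than $4\ell$ apart. It suffices to prove \eqref{e.claim} for the sum over one class, conditionally on all the coefficients outside it. Then $T_p$ is a function of $b_p$ alone, so these operators are independent.

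\smallskip
\emph{The mean.} Let $w=\tilde\Psi_0(t',a',P')$, with $(t',a')$ assigned to $p$. By lemma \ref{l.fields}(1), the map
\[
b_p\longmapsto\eps^{-1}\big(\hat\Phi w-\hat\Phi w|_{b_p=0}\big)
\]
differs by $O(\eps\ell^{-C})$ in $C^3$ from the linear map $b_p\mapsto D\hat\psi(w)\sum_ib_{p,i}\hat X_{k,p,i}(w)$. By lemma \ref{l.fields}(2), this linear map is bounded and uniformly onto. So it can be completed by linear coordinates to a map $C^3$-close to a uniformly invertible one. Changing variables and integrating out the added coordinates, we see that the law of $\hat\Phi w$ has a density $\varrho$ on $\fX$, with bounded support and Lipschitz constant at most $C\eps^{-D-1}$.

Integrating first in $y$ and $P'$, we get for $z=(x,\fs,P)$
\[
\EE K_\sigma(z,\hat\Phi w)=\int\varrho\big(x,\fu,\Theta(\fs,\fu)^{-1}P\big)\,d\fu+O(\sigma\eps^{-D-1}).
\]
The main term does not depend on $\sigma$. Hence $|\EE\Delta(z,\hat\Phi w)|\le C\sigma_k\eps^{-D-1}=C\eps$, and
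\begin{equation}\label{e.mean}
\Big\|\sum_p\EE T_p\Big\|\le C\eps .
\end{equation}

\smallskip
\emph{The fluctuation.} Let $1_p$ be the indicator of $\{(t,a):d(\pi x_0(t,a),p)\le2\ell\}$. The kernel of $T_p$ vanishes outside the support of $1_p1'_p$. The maps $x_0$ and $y_0$ parametrize stable and unstable foliations of maps in $\cU$, so they have bounded Jacobians. Also $\Phi$ preserves $m$. By Schur's test,
\[
|\langle T_pV,U\rangle|\le C\norm{U1_p}_2\norm{V1'_p}_2 .
\]
For fixed $t$, the set of $a$ with $1_p(t,a)=1$ has diameter at most $C\ell$ by \eqref{e.leaf}, while $a$ ranges over a cube of side $4\rho$. Since $U$ does not depend on $a$, and likewise for $V$,
\[
\norm{U1_p}_2^2\le C\frac\ell\rho\norm U_2^2,\qquad \norm{V1'_p}_2^2\le C\frac\ell\rho\norm V_2^2 .
\]
Moreover $\sum_p1_p\le C$ and $\sum_p1'_p\le1$. It follows that
\[
\sum_p\norm{T_pV}_2^2\le C\frac\ell\rho\norm V_2^2,\qquad \sum_p\norm{T_p^*U}_2^2\le C\frac\ell\rho\norm U_2^2 .
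\]
So $\sum T_p^*T_p$ and $\sum T_pT_p^*$ have operator norm at most $C\ell/\rho$. Their traces are at most $2^{Ck^2}$, by the bound on $\Delta$.

For a positive operator $S$ we have $\norm{S^{1/2}}_{S_\nu}\le\norm S^{1/2-1/\nu}(\operatorname{tr}S)^{1/\nu}$. With $\nu=k^2$, the maximum in \eqref{e.kh} is therefore at most $C(\ell/\rho)^{1/2}$, for every value of the coefficients. By symmetrization and \eqref{e.kh},
\[
\EE\Big\|\sum_p(T_p-\EE T_p)\Big\|\le2\,\EE\Big\|\sum_p\pm T_p\Big\|\le Ck(\ell/\rho)^{1/2}.
\]
Together with \eqref{e.mean}, this proves \eqref{e.claim}.

\medskip
Finally, there are at most $C\rho^{-n}=C\ell^{-1/4}$ points $q$, so $\sum_q\EE\norm{T^q}\le Ck\ell^{1/8}$. Since $\tau=k^3$, the other terms of \eqref{e.reduce} are also exponentially small in $k$. This proves lemma \ref{l.scale}. \qed

\medskip
It remains to prove the last assertion of proposition \ref{p.main}. Regularity of the plaques was used only to define and compare the holonomies $H$. For functions on $M$ we keep all the plaques, omit the flags and frames, and take $\fX=M$ and $K_\sigma(x,y)=\chi_\sigma(x-y)$. The argument of this section then applies without further change.

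\section{Further applications and questions}

\subsection{Open sets of non-uniformly hyperbolic maps}
In theorems \ref{t.A} and \ref{t.B}, the almost everywhere statement holds on a residual set. We do not know whether it always holds on an open and dense set. It does so inside any open subset of $\cC^r$ in which stable ergodicity is dense, because $m(Z(g))<1$ implies $m(Z(g))=0$ when $g$ is ergodic. This applies to the center bunched skew products with surface fibers for which Horita and Sambarino \cite{HS} proved $C^r$-density of stable ergodicity. Among these maps, non-uniform hyperbolicity holds on a $C^r$-open and $C^r$-dense set.

\subsection{The other exponents}
Our results separate the two extremal center exponents. Outside the cases of corollary \ref{c.nuh}, they do not exclude that some center exponent vanishes. \emph{Is the center spectrum of a $C^r$-generic map simple and free of zeros?}

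\subsection{Fixed base dynamics}
As in the first theorem of \cite{OP}, the base map of an element of $SP^r(M)$ is allowed to vary, and our perturbation does change it. We have not treated skew products over a fixed hyperbolic homeomorphism, or random products of finitely many diffeomorphisms. \emph{Is positivity of the exponent $C^r$-dense among random products, without the ergodicity assumption of \cite{BM}?}

\end{document}
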